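\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\lrar}{\longrightarrow}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\baselineskip=16pt

\title[Arithmetic Reznikov theorem]{The heights of the Chern classes of a unitary bundle, and an arithmetic Reznikov theorem}
\author{Claude}
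\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Chern classes in degrees $\geq 3$ of a unitary flat bundle on a smooth projective variety over a number field lie in the kernel of the Beilinson--Bloch height pairing. We also prove that every component of degree $\geq 2$ of its Chern character has height zero, whenever the height is defined. The same holds for unitary parabolic bundles with rational weights. The main step is to show that the $n$-th symmetric power of the bundle, twisted by a fixed ample line bundle, is generated by sections of height $O(n^2)$, whatever the dimension of the variety.
\end{abstract}

\maketitle

\section{Introduction}

Reznikov \cite{Reznikov} proved Bloch's conjecture \cite{Bloch1} that the Chern classes $c_p$, $p\geq 2$, of a flat bundle on a smooth projective variety vanish in rational Deligne cohomology. Iyer and Simpson extended this to the parabolic bundle of a local system with finite monodromy at infinity in \cite{IS2}, and recently to quasi-unipotent monodromy in \cite{IS3}.

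The question behind these works concerns Chow groups. If the variety and the bundle are defined over a number field, the conjectures of Bloch and Beilinson predict that the same classes vanish modulo rational equivalence, up to torsion. For Gauss--Manin bundles this is Esnault's conjecture. The Riemann--Roch theorem gives it in weight one \cite{vdG}, \cite{EV} and for the alternating sum over all weights \cite{IS1}. Langer \cite{Langer} has results for some non-rigid flat bundles, and Esnault and Harris \cite{EH} study the $\ell$-adic classes of flat automorphic bundles. The prediction is open even for unitary monodromy. This case includes the flat bundles attached to the compact places of a Shimura variety.

Besides its Abel--Jacobi image, a homologically trivial cycle over a number field has a second basic invariant, namely its height pairing with other cycles \cite{Beilinson}, \cite{Bloch2}. This pairing is expected to be nondegenerate. It is not known to factor through the Abel--Jacobi map, so Reznikov's theorem does not determine it. In this paper we prove an analogue of Reznikov's theorem for heights, in the unitary case.

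Let $X$ be a smooth projective variety of dimension $d$ over a number field $K$, with a regular projective model over $\cO_K$. Chow groups have rational coefficients. A class is \emph{admissible} if it extends to an arithmetic cycle with zero curvature which is numerically trivial on all special fibres. These are the classes on which the pairing $\langle\ ,\ \rangle$ is defined (see \S\ref{pairing}). Conjecturally all homologically trivial classes are admissible.

\begin{theorem}\label{main}
Suppose $E$ is a unitary bundle on $X$, or a unitary parabolic bundle with rational weights.

{\rm (a)} If $z\in CH^p(X)$ is a polynomial in the Chern classes of $E$ and $p\geq 3$, then $\langle z,w\rangle=0$ for every admissible $w\in CH^{d+1-p}(X)$.

{\rm (b)} If $\ch_2(E)$ is admissible, then $\langle w,\ch_2(E)\rangle=0$ for every $w\in CH^{d-1}(X)$ in the ideal generated by the Chern classes of positive degree of unitary (parabolic) bundles.

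In particular, if $p\geq 2$ and $\ch_p(E)$ is admissible, then its height with respect to any polarization $H$ vanishes:
$$
\langle H^{d+1-2p}\cdot\ch_p(E),\,\ch_p(E)\rangle=0\qquad (2p\leq d+1).
$$
\end{theorem}

The bundle need not be rigid or of geometric origin, and nothing is assumed about its reductions modulo primes. Part (a) extends to all flat bundles whose monodromy can be deformed to a unitary representation (Corollary \ref{deform}). We do not obtain vanishing in the Chow groups. The other flat bundles, and the pairing of $\ch_2(E)$ with an arbitrary admissible one-cycle, also remain outside our method.

Part (a) is deduced from the following estimate. Heights of sections are defined in \S\ref{heights}.

\begin{theorem}\label{small}
Suppose $d\geq 2$, let $H$ be the very ample line bundle of Lemma \ref{vanishing}, and let $E$ be a unitary bundle on $X$. After a finite extension of $K$, the bundles $\Sym^nE\otimes H^2$ are generated at every point by global sections of height $O(n^2)$.
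\end{theorem}

The degree $p$ part of $\ch(\Sym^nE)$, divided by the rank, grows like $n^p$. Theorem \ref{small} limits the growth of its heights to $n^2$, and this forces the vanishing for $p\geq 3$. General arguments only give $O(n^{d+1})$ in place of $O(n^2)$, which is useless since $p\leq d$. To reach the exponent $2$, we fibre a blow-up of $X$ in curves over $\p^{d-1}$ and twist by $\cO(n)$ from the base. By Kodaira vanishing this tensors the space of sections with a space of polynomials of dimension about $n^{d-1}$, and the general bound is then shared among that many copies.

For sums of line bundles, Theorem \ref{main} follows from the behaviour of heights under multiplication on an abelian variety, as in K\"unnemann's work \cite{Kunnemann}. In higher rank the closest result is the arithmetic Bogomolov inequality of Miyaoka, Moriwaki \cite{Moriwaki} and Soul\'e \cite{Soule}, which we use for (b). The idea of detecting Chern classes through the growth of symmetric powers goes back to Bogomolov. Siegel's lemma and the near-additivity of heights of products are standard tools of transcendence theory. For Gauss--Manin bundles, Maillot and R\"ossler \cite{MR} have conjectured an exact formula for the arithmetic Chern character.

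In \S\ref{unitary} we give the definitions and a slightly more general form of Theorem \ref{main}. In \S\ref{reduction} we reduce part (a) to Theorem \ref{small}, which is proved in \S\ref{heights} and \S\ref{construction}. Part (b) is proved in \S\ref{second}, and deformations are treated in \S\ref{variants}.

\section{Unitary bundles and the height pairing}\label{unitary}

We take $X$ to be geometrically connected and fix an embedding $K\subset\C$. An \emph{alteration} of $X$ is a surjective generically finite map $X'\to X$, with $X'$ smooth, projective and geometrically connected over a finite extension of $K$. Implied constants never depend on $n$.

\subsection{Definition}
A vector bundle $E$ on $X$ will be called \emph{unitary} if $E_\C$ is a successive extension of bundles with flat unitary connections. Equivalently, $E$ is numerically flat, that is, $E$ and $E^\vee$ are nef \cite[Theorem 1.18]{DPS}. This class is stable under direct sums, tensor products, duals, Schur functors and pullbacks. Its Chern classes of positive degree are homologically trivial.

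A locally abelian parabolic bundle with rational weights pulls back to an ordinary bundle on a Kawamata covering, compatibly with Chern characters \cite{IS1}. We call it \emph{unitary} if this ordinary bundle is unitary. This holds for the parabolic bundle of a unitary local system with finite monodromy at infinity \cite[\S 10]{IS2}. Its Chern character is given explicitly by \cite[Theorem 1.1]{IS2}.

\begin{lemma}\label{vanishing}
Let $A$ be very ample and put $H=\omega_X\otimes A^{d+2}$. Then $H$ is very ample, and for every unitary bundle $V$ and every $j\geq 1$:

{\rm (a)} $H^i(X,V\otimes H^{-j})=0$ for $i<d$;

{\rm (b)} $V\otimes H^j$ is globally generated and $h^0(V\otimes H^j)=\rk(V)\,h^0(H^j)$.
\end{lemma}
\begin{proof}
By Nakano's vanishing theorem, $\omega_X\otimes V\otimes B$ has no higher cohomology if $B$ is an ample line bundle. Now apply Serre duality, Castelnuovo--Mumford regularity and Riemann--Roch.
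\end{proof}

\subsection{Segre classes}
Let $E$ have rank $f+1$, let $\pi:\p(E)\to X$ be the bundle of rank one quotients, and put $L=\cO(1)$. The Segre classes $s_p(E)=\pi_*(L^{f+p})$ satisfy
\begin{equation}\label{segre}
\sum_{p\geq 0}s_p(E)=\exp\Big(\sum_{k\geq 1}(k-1)!\,\ch_k(E)\Big).
\end{equation}
If $E$ is unitary, then $L$ is nef and $L+\delta H$ is ample for all $\delta>0$. We omit pullbacks from the notation.

\begin{lemma}\label{span}
For $p\geq 1$, the degree $p$ part of the $\Q$-algebra generated by the Chern classes of unitary bundles is spanned by the classes $s_p(E)$ with $E$ unitary.
\end{lemma}
\begin{proof}
Let $\Lambda\subset K_0(X)_\Q$ be the span of the unitary bundles. The class $s_p(\bigoplus E_i^{\oplus j_i})$ is a polynomial in the $j_i$. Hence the span of the $s_p(E)$ contains the degree $p$ part of the right side of \eqref{segre} for every element of $\Lambda$. Since $\Lambda$ is stable under Adams operations, $\ch(\Lambda)$ is a graded subspace. So the span contains the degree $p$ part of $\exp(u)$ for all $u\in\ch(\Lambda)$ without constant term. Polarizing in $u$ gives all the products.
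\end{proof}

\subsection{The height pairing}\label{pairing}
Let $\cX$ be a regular, flat, projective model of $X$ over $\cO_K$. We use the arithmetic Chow groups of \cite{GS}. A class $\alpha\in\wh{CH}{}^{k+1}(\cX)$ has a curvature form $\omega(\alpha)$, and a smooth form $\eta$ defines a class $a(\eta)$. For a cycle $\mathcal Z$ of dimension $k+1$ on $\cX$, let $(\alpha\,|\,\mathcal Z)\in\R$ be the arithmetic degree of $\alpha$ along $\mathcal Z$. Its projection formulas are in \cite[\S 2.3]{BGS}.

A class $\wh w\in\wh{CH}{}^{k+1}(\cX)$ is \emph{flat} if $\omega(\wh w)=0$ and $(\wh w\,|\,\mathcal Z)=0$ for all vertical $\mathcal Z$. Its image $w\in CH^{k+1}(X)$ is then called \emph{admissible}.

An arithmetic class with zero image in $CH(X)$ is the sum of a vertical cycle and a class $a(\eta)$, so it is orthogonal to the flat classes. Therefore, for $z\in CH_k(X)$, the number
$$
\langle z,w\rangle:=\wh{\deg}(\wh z\cdot\wh w)
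$$
is independent of the lifting $\wh z$ of $z$. If $z$ is represented by a cycle $Z$ with closure $\ov Z$, it equals $(\wh w\,|\,\ov Z)$. For admissible $z$ this is the Beilinson--Bloch pairing, up to normalization. Our vanishing statements hold for every choice of $\wh w$.

The same orthogonality shows that the flat classes form an ideal, so that
\begin{equation}\label{ideal}
\langle y\cdot z,w\rangle=\langle z,y\cdot w\rangle .
\end{equation}
By the projection formula, flat classes are stable under pullback between regular models.

\subsection{Statement of the main theorem}
Let $\cU^p(X)\subset CH^p(X)$ consist of the classes which become, on some alteration, polynomials in the Chern classes of unitary bundles. These spaces form a graded ring, which contains the Chern classes of unitary parabolic bundles. In view of \eqref{ideal}, Theorem \ref{main} is contained in the following statement.

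\begin{theorem}\label{precise}
{\rm (a)} If $p\geq 3$ and $z\in\cU^p(X)$, then $\langle z,w\rangle=0$ for all admissible $w\in CH^{d+1-p}(X)$.

{\rm (b)} Suppose $z\in CH^2(X)$ is admissible and becomes, on some alteration, the class $\ch_2$ of a unitary bundle. Then $\langle w,z\rangle=0$ for all $w\in CH_1(X)$ in the ideal generated by $\cU^{>0}(X)$.
\end{theorem}

\section{Reduction to the existence of small sections}\label{reduction}

For an effective cycle $Z$ in a projective space over $K$, let $h(Z)\geq 0$ be the height of its closure for the Fubini--Study metric \cite{BGS}. For a subvariety $Z$ of dimension $k$, let $e(Z)$ be the infimum of the numbers $t$ such that the points of absolute height $\leq t$ are Zariski dense in $Z$. Zhang's theorem \cite[Theorem 5.2]{Zhang} gives
\begin{equation}\label{zhang}
e(Z)\ \leq\ \frac{h(Z)}{[K:\Q]\deg Z}\ \leq\ (k+1)\,e(Z).
\end{equation}
Recall also that a morphism $\varphi$ of quasi-projective varieties satisfies $h(\varphi(x))\leq C(h(x)+1)$ on algebraic points.

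Embed $X\subset\p^m$ by $H$. Call a linear map $\lambda:CH_k(X)\to\R$ \emph{moderate} if there is a constant $C$ such that
$$
|\lambda(Z)|\leq C\,(h(Z)+\deg Z)
$$
for all effective $k$-cycles $Z$. If $g:X'\to X$ is an alteration and $Z\subset X'$ is a subvariety, then $\deg g_*Z\leq C\deg Z$ and $e(g(Z))\leq C(e(Z)+1)$. So $\lambda\circ g_*$ is again moderate, by \eqref{zhang}.

\begin{lemma}\label{moderate}
If $w$ is admissible, then $\langle\,\cdot\,,w\rangle$ is moderate.
\end{lemma}
\begin{proof}
We bound $(\alpha\,|\,\ov Z)$ for any $\alpha\in\wh{CH}{}^{k+1}(\cX)$. The group $CH^{k+1}(\cX)$ is spanned by the classes $\ch_{k+1}(\cF)$ of vector bundles. These are polynomial under twisting by powers of an ample line bundle, so it suffices to take bundles for which $\cO_{\p(\cF)}(1)$ is very ample. By \eqref{segre}, $\ch_{k+1}(\cF)$ is a linear combination of the $s_{k+1}(\cF^{\oplus j})$. Hence $\wh{CH}{}^{k+1}(\cX)$ is spanned by the classes
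\begin{equation}\label{generators}
a(\eta)\qquad\mbox{and}\qquad q_*\big(\wh c_1(\cO(1))^{\rk\cF+k}\big).
\end{equation}
Here $q:\p(\cF)\to\cX$ is the projection, and $\cO(1)$ has the Fubini--Study metric of a projective embedding.

The first kind contributes $O(\deg Z)$. The second contributes $h(q^{-1}Z)$. Take $Z$ irreducible. Then $\deg q^{-1}Z=s_k(\cF)\cdot Z=O(\deg Z)$. Trivializing $\cF$ on a finite open covering of $X$ gives $e(q^{-1}Z)=O(e(Z)+1)$. We conclude by both inequalities in \eqref{zhang}.
\end{proof}

We use the following fact twice. On a projective variety over $K$ there is a Zariski dense set of algebraic points on which every Weil height is bounded. It suffices to take the inverse image, under a finite map onto a projective space, of the points whose coordinates are roots of unity.

Theorem \ref{small} enters in the following form. For fixed models and metrics, $nL+2H$ has integral sections without common zero on $\p(E)$, whose sup norms are at most $\exp O(n^2)$.

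\begin{proposition}\label{cycles}
Let $E$ be a unitary bundle of rank $f+1$ for which the conclusion of Theorem \ref{small} holds over $K$, and let $1\leq p\leq d$. Then $\pi_*(nL+3H)^{f+p}$ is represented by an effective cycle $Z_n$ with
$$
\deg Z_n=O(n^f),\qquad h(Z_n)=O(n^{f+2}).
$$
\end{proposition}
\begin{proof}
We may take the small sections to be linearly independent. They define $\varphi:\p(E)\to\p^N$ with $N=O(n^f)$, and
$$
h(\varphi(y))\leq n\,h_L(y)+2h_H(y)+O(n^2).
$$
The right side is $O(n^2)$ on a Zariski dense set. Let $T_0$ be the direct image of $[\p(E)]$ under $(\varphi,\pi)$ in $\p^N\times\p^m$, which we embed by the Segre map. The hyperplane class pulls back to the ample class $nL+3H$. As the $s_j(E)$ with $j>0$ are numerically trivial,
$$
\deg T_0=(nL+3H)^{f+d}=O(n^f).
$$
By \eqref{zhang}, $h(T_0)=O(n^{f+2})$.

Cut $T_0$ successively by $f+p$ hyperplanes. At each step there are at most $\deg T_0$ components to avoid, so we can obtain a proper intersection using a linear form with integer coefficients bounded by $\deg T_0$. By the inductive formula for heights \cite[\S 3.2]{BGS}, each cut increases the height by at most $O(n^f\log n)$. Let $T$ be the resulting cycle and let $Z_n$ be its direct image in $\p^m$. By the projection formula, $Z_n$ has the required class in $CH^p(X)$.

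The degree and the height of $T$ are sums of mixed degrees and mixed heights for the two factors. All of these are nonnegative, and they include $\deg Z_n$ and $h(Z_n)$ respectively.
\end{proof}

\begin{corollary}\label{kernel}
Assume Theorem \ref{small}. Then every moderate $\lambda$ vanishes on $\cU^p(X)$ for $p\geq 3$. In particular, Theorem \ref{precise}{\rm (a)} holds.
\end{corollary}
\begin{proof}
We may assume $p\leq d$. For an alteration $g$ we have $g_*g^*z=(\deg g)z$, and $\lambda\circ g_*$ is moderate. By Lemma \ref{span}, it therefore suffices to treat $z=s_p(E)$ with $E$ as in Proposition \ref{cycles}. The function $n\mapsto\lambda(\pi_*(nL+3H)^{f+p})$ is a polynomial, in which the coefficient of $n^{f+p}$ is $\lambda(s_p(E))$. By the proposition this function is $O(n^{f+2})$, so that coefficient is zero.
\end{proof}

\section{Heights of spaces of sections}\label{heights}

\subsection{Normed spaces}
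The index $v$ runs over the primes of $\cO_K$ and the embeddings $K\to\C$, with absolute values normalized so that the product formula holds. Consider a finite-dimensional $K$-vector space $V$ with an $\cO_K$-lattice and with hermitian norms at infinity, compatible with conjugation. The lattice defines norms at the primes. Subspaces and quotients inherit such a structure. Put
$$
h(V)=-\wh{\deg}\,V,\qquad h(s)=h(Ks)=\sum_v\log\|s\|_v\quad(0\neq s\in V).
$$
After multiplication by an element of $K^*$, a vector $s$ lies in the lattice and has norm at most $\exp(h(s)/[K:\Q]+O(1))$ at each embedding. For a nonzero linear map $\varphi$ put $h(\varphi)=\sum_v\log\|\varphi\|_v$. We use three standard properties.
\begin{itemize}
\item[(H1)] For $B\subset V$, we have $h(V)=h(B)+h(V/B)$.
\item[(H2)] $h(\varphi V)\leq h(V/\ker\varphi)+h(\varphi)\rk\varphi$.
\item[(H3)] Every basis $s_1,\ldots,s_k$ satisfies $h(V)\leq\sum h(s_i)$. Some basis satisfies $\sum h(s_i)\leq h(V)+O(k\log(k+1))$, with a constant depending only on $K$.
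\end{itemize}
The last assertion is Minkowski's second theorem over $K$, or Siegel's lemma \cite{BV}.

\subsection{Sections of line bundles}
Let $\cY$ be a normal, flat, projective $\cO_K$-scheme whose generic fibre $Y$ is smooth and geometrically connected of dimension $D\geq 1$. Fix finitely many line bundles $M_i$ on $\cY$ with smooth hermitian metrics. A line bundle $M=\bigotimes M_i^{a_i}$ has \emph{size} $\sum|a_i|$. The space $H^0(Y,M)$ carries the lattice $H^0(\cY,M)$ and the sup norms.

A norm on $\C^k$ is within a factor $\sqrt{2k}$ of a hermitian norm, and we make this replacement when we apply (H1)--(H3). All dimensions below are polynomially bounded in $n$. The resulting errors are thus $O(\log n)$ per dimension, and are absorbed in our estimates.

\begin{lemma}\label{general}
Let $M$ and $M'$ have size $O(n)$, with nonzero sections $s$ and $t$.

{\rm (a)} There are constants $c_v\geq 0$, zero for almost all $v$, such that
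$$
e^{-c_vn}\|s\|_v\|t\|_v\leq\|st\|_v\leq\|s\|_v\|t\|_v .
$$

{\rm (b)} $h(s)\geq -O(n)$, and $h(B)\geq -O(n)\dim B$ for all subspaces $B\subset H^0(Y,M)$.

{\rm (c)} $h(H^0(Y,M))\leq O(n^{D+1})$.
\end{lemma}
\begin{proof}
(a) Only the lower bound needs proof. At an embedding, fix a K\"ahler form $\omega$ and a smooth probability measure $\mu$. The function $\log\|s\|$ is $Cn\omega$-plurisubharmonic. Compactness of the normalized $\omega$-plurisubharmonic functions in $L^1$ gives $\int\log\|s\|\,d\mu\geq\log\|s\|_v-O(n)$. Add this to the same inequality for $t$. The argument applies equally to sections over $\C$.

At almost all primes the fibre $\cY_v$ is integral, and then the norm is multiplicative.

At one of the remaining primes, normalize $\|s\|_v=\|t\|_v=1$. It suffices to show that ${\rm ord}_F(s)=O(n)$ for every component $F$ of $\cY_v$, and likewise for $t$. For some component $F'$ we have ${\rm ord}_{F'}(s)=O(1)$, since $s$ is not divisible by a uniformizer. Choose a relatively ample $A$ such that all the $A\otimes M_i^{\pm1}$ are very ample on $Y$. Multiply $s$ by a monomial in fixed integral sections of these bundles. This changes all the orders by $O(n)$, and lets us assume that $M=A^k$ with $k=O(n)$.

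The localization of $\bigoplus_kH^0(\cY,A^k)$ at the vertex over $v$ is normal and excellent, hence analytically irreducible. Each $F$ gives a divisorial valuation centred at its maximal ideal,
$$
\nu_F\Big(\sum s_k\Big)=\min_k\,({\rm ord}_F(s_k)+k).
$$
The Izumi--Rees theorem \cite{Rees} says that any two such valuations on such a ring are bounded by constant multiples of each other. Thus $\nu_F(s)\leq C\nu_{F'}(s)=O(n)$.

(b) Evaluate $s$ at a point $y$ outside its divisor, in a fixed Zariski dense set of bounded height. The product formula gives $h(s)\geq-[K:\Q]\,h_M(y)\geq -O(n)$. The second assertion follows from (H3).

(c) Add a metrized $A$ as above to the list of the $M_i$, and let $k$ be the size of $M$. Using monomials in two general collections of sections of the $A\otimes M_i^{\pm1}$, we obtain integral sections $g,g'$ of $A^k\otimes M^{-1}$ with sup norms at most $e^{O(n)}$ and with no common component. The sequence
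$$
0\lrar H^0(M)\xrightarrow{(g,\,g')}H^0(A^k)^{\oplus2}\xrightarrow{(g',\,-g)}H^0(A^{2k}\otimes M^{-1})
$$
is exact. The ring $\bigoplus H^0(Y,A^k)$ is finitely generated, so the middle term has a basis of vectors of height at most $O(n)$. Its dimension is $O(n^D)$, so its height is at most $O(n^{D+1})$. Applying (H1), (H2) and (b) to the last map, we find that its kernel has height at most $O(n^{D+1})$. By (a) and (b), the inverse isomorphism from this kernel to $H^0(M)$ has height at most $O(n)$. Now apply (H2) again.
\end{proof}

\section{Construction of small sections}\label{construction}

In this section we prove Theorem \ref{small}. Let $E$ be unitary of rank $f+1$, and write
$$
R_n=\rk\Sym^nE=\binom{n+f}{f},\qquad W_{a,j}=H^0(X,\Sym^aE\otimes H^j).
$$

\subsection{A fibration in curves}
Choose $d$ general sections of $H^3$. Their common zero scheme $\Sigma$ is finite and reduced, and after extending $K$ its points are rational. Let $\wt X\subset X\times\p^{d-1}$ be the blow-up of $\Sigma$. Its exceptional divisor is $\Sigma\times\p^{d-1}$. Let $U$ be the pullback of $\cO(1)$ from $\p^{d-1}$, and put $P_n=H^0(\p^{d-1},\cO(n))$.

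\begin{lemma}\label{koszul}
Suppose $V$ is unitary and $j\in\{1,2\}$.

{\rm (a)} The restriction $H^0(X,V\otimes H^j)\to H^0(\Sigma,V\otimes H^j)$ is injective.

{\rm (b)} The map $H^0(X,V\otimes H^j)\otimes P_n\to H^0(\wt X,V\otimes H^j\otimes U^n)$ is bijective.
\end{lemma}
\begin{proof}
For $i\geq1$, the bundle $V\otimes H^{j-3i}$ has no cohomology in degrees $<d$, by Lemma \ref{vanishing}. The Koszul resolution of $\Sigma$ then gives (a).

Let $Q$ be the universal quotient bundle of rank $d-1$ on $\p^{d-1}$. Then $\wt X$ is the zero scheme of a regular section of $H^3\boxtimes Q$. Its ideal, twisted by $(V\otimes H^j)\boxtimes\cO(n)$, is resolved by the bundles
$$
(V\otimes H^{j-3i})\boxtimes(\Lambda^iQ^\vee)(n),\qquad 1\leq i\leq d-1 .
$$
These have no cohomology in degrees $<d$. So the twisted ideal has $H^0=H^1=0$, which proves (b).
\end{proof}

Choose a normal projective model of $\wt X$ on which $E$, $H$ and $U$ extend to vector bundles; this can be arranged by a blow-up. Choose hermitian metrics on them. We apply \S\ref{heights} to the projective bundle $\cY$ of the extension of $E$, with the line bundles $L$, $H$ and $U$. Here $D=f+d$. This defines heights on $W_{a,j}=H^0(Y,aL+jH)$ and on the two spaces
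$$
S=H^0(Y,nL+H+nU),\qquad S'=H^0(Y,2nL+2H+nU).
$$
By Lemma \ref{koszul}, $S=W_{n,1}\otimes P_n$ and $S'=W_{2n,2}\otimes P_n$ as vector spaces. Thus $N:=\dim S$ and $\dim S'$ both have order $n^{f+d-1}$. Lemma \ref{general}(c) now reads
\begin{equation}\label{average}
h(S)\leq O(n^2N),\qquad h(S')\leq O(n^2N).
\end{equation}
The norms on $S$ need not be close to the tensor product norms, so this does not yet bound $h(W_{n,1})$. We compare the two spaces on the exceptional divisor, where the norms are exactly tensor products.

\subsection{Restriction to the exceptional divisor}
Choose bases of the fibres of $E$ and $H$ at the points of $\Sigma$. The part of $Y$ over $\Sigma$ is then a disjoint union of copies of $\p^f\times\p^{d-1}$. Let $\rho$ denote restriction to it. This map sends a section to a tuple of bihomogeneous polynomials, and it is injective on $W_{n,1}$, $S$ and $S'$ by Lemma \ref{koszul}.

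Give the spaces of such tuples the lattice and the hermitian norms for which the monomials form an orthonormal basis. All their subspaces have nonnegative height, and
\begin{equation}\label{tensor}
h(\rho S)=h(\rho W_{n,1}\otimes P_n)=\dim P_n\cdot h(\rho W_{n,1}).
\end{equation}
The metrics induced by $\cY$ on the restrictions of $L$, $H$ and $U$ agree with the standard ones at almost all places, and are comparable to them elsewhere. Moreover, the coefficient norm of a polynomial is bounded by its sup norm on the unit torus. Hence $h(\rho)\leq O(n)$ on $S$ and on $S'$.

\begin{proposition}\label{extension}
Every nonzero $s\in W_{n,1}$ satisfies $h(s)\leq h(\rho s)+O(n^2)$.
\end{proposition}
\begin{proof}
Consider the subspace $B=s\cdot S\subset S'$, of dimension $N$. By Lemma \ref{general}(a), division by $s$ is a map $B\to S$ of height at most $-h(s)+O(n)$. So (H2) gives
\begin{equation}\label{one}
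h(B)\geq h(S)+N\,h(s)-O(nN).
\end{equation}
Multiplication by $\rho s$ is a bijection $\rho S\to\rho B$ of height at most $h(\rho s)+O(n)$. Also $h(\rho S)\leq h(S)+O(nN)$. Therefore
\begin{equation}\label{two}
h(\rho B)\leq h(S)+N\,h(\rho s)+O(nN).
\end{equation}
Finally, apply (H1) and (H2) to the bijection $S'/B\to\rho S'/\rho B$, whose height is at most $O(n)$. We get
$$
h(B)-h(\rho B)\leq h(S')-h(\rho S')+O(nN)\leq O(n^2N),
$$
using \eqref{average} and $h(\rho S')\geq0$. By \eqref{one} and \eqref{two}, the left side is at least $N(h(s)-h(\rho s))-O(nN)$. Divide by $N$.
\end{proof}

\begin{corollary}\label{most}
Fix $\delta>0$. Then $W_{n,1}$ has a subspace of codimension at most $\delta R_n$ which is spanned by sections of height $O(n^2)$.
\end{corollary}
\begin{proof}
By \eqref{average} and (H2) we have $h(\rho S)\leq O(n^2N)$. So \eqref{tensor} gives $h(\rho W_{n,1})\leq O(n^2R_n)$. By (H3) there is a basis $(s_i)$ of $W_{n,1}$ with $\sum h(\rho s_i)\leq Cn^2R_n$. The terms are nonnegative, so at most $\delta R_n$ of them exceed $Cn^2/\delta$. Apply Proposition \ref{extension} to the others.
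\end{proof}

\subsection{Removing the base points}
The sections of Corollary \ref{most} could have common zeros on $\p(E)$. We remove these by contracting with small sections for the dual bundle.

\begin{proof}[Proof of Theorem \ref{small}]
Fix $\delta<1/(1+2^f)$. Corollary \ref{most}, applied to $E$ and to $E^\vee$ with the dual model and metric, gives subspaces
$$
A\subset H^0(\Sym^{2n}E\otimes H),\qquad B\subset H^0(\Sym^nE^\vee\otimes H)
$$
of codimensions at most $\delta R_{2n}$ and $\delta R_n$, spanned by sections of height $O(n^2)$.

Let $\Sym E^\vee$ act on $\Sym E$ by differential operators along the fibres. For $s\in A$ and $t\in B$ this gives a section $t(\partial)s\in W_{n,2}$. The operation preserves integral sections, and its norm at infinity is at most $(2n)!\,e^{O(n)}$. So the span of the $t(\partial)s$ is spanned by sections of height $O(n^2)$.

We claim that these sections generate $\Sym^nE\otimes H^2$ at each $x\in X(\ov K)$. Trivialize $H$ at $x$. By Lemma \ref{vanishing}(b), the images $A_x$ and $B_x$ in the fibres have codimensions at most $\delta R_{2n}$ and $\delta R_n$. Differentiation gives a perfect pairing between $\Sym^aE_x^\vee$ and $\Sym^aE_x$ for every $a$. If the claim fails, there is therefore a nonzero $u\in\Sym^nE_x^\vee$ such that
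$$
(ut)(\partial)s=u(\partial)\,t(\partial)s=0\qquad\mbox{for all } s\in A_x,\ t\in B_x .
$$
In other words, $uB_x\subset A_x^\perp$. Multiplication by $u$ is injective, so
$$
(1-\delta)R_n\leq\delta R_{2n}\leq\delta\,2^fR_n .
$$
This contradicts the choice of $\delta$.
\end{proof}

The sections just obtained are pulled back from $X$. Measuring them on a model of $\wt X$ does not affect the proof of Proposition \ref{cycles}, which uses only a Zariski dense set of points. By Corollary \ref{kernel}, the proof of Theorem \ref{precise}(a) is complete.

\section{The second Chern character}\label{second}

For $p=2$, the two rates of growth in Corollary \ref{kernel} coincide. We use positivity instead.

Call a class \emph{effective} if it is a nonnegative rational combination of subvarieties. Call $w\in CH^p(X)$ \emph{infinitesimal} if there is an effective class $\Theta$ such that $\epsilon\Theta+w$ and $\epsilon\Theta-w$ are effective for all rational $\epsilon>0$. The infinitesimal classes have degree zero, form a vector space, and are stable under proper direct image. Every subvariety is a component of a complete intersection, so
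\begin{equation}\label{dominate}
CH^p\pm y\ \mbox{ is effective for any given } y\in CH^p(X)\mbox{ and } C\gg0 .
\end{equation}

\begin{lemma}\label{infinitesimal}
Every homogeneous class in the ideal generated by $\cU^{>0}(X)$ is infinitesimal.
\end{lemma}
\begin{proof}
By the projection formula and Lemma \ref{span}, such a class is a combination of direct images of classes $s_p(E)$, where $p\geq1$ and $E$ is a unitary bundle on some smooth projective variety. So it suffices to treat $s_p(E)$ on $X$, with $p\leq d$.

The class $\pi_*(L+\epsilon H)^{f+p}$ is effective, because $L+\epsilon H$ is ample. It is a polynomial in $\epsilon$ with constant term $s_p(E)$. By \eqref{dominate}, $s_p(E)+C\epsilon H^p$ is effective for $\epsilon\leq1$.

For the other sign, put $\delta=\epsilon/(df+1)$. Let $T\subset\p(E)$ be a smooth complete intersection of $f$ very ample divisors proportional to $L+\delta H$. The classes $H$ and $L$ are nef on the $d$-fold $T$, and
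$$
H^{d-1}\cdot L\cdot T=f\delta\;H^d\cdot T .
$$
Thus $(\epsilon H)^d>d\,(\epsilon H)^{d-1}\cdot L$ on $T$. By Siu's criterion \cite[Theorem 2.2.15]{Lazarsfeld}, $\epsilon H-L$ is big on $T$, hence effective. It follows that
$$
\pi_*\big((L+\delta H)^{f+p-1}(\epsilon H-L)\big)
$$
is effective. This is a polynomial in $\epsilon$ with constant term $-s_p(E)$, and we conclude as before.
\end{proof}

We recall the arithmetic Bogomolov inequality \cite{Moriwaki}, \cite{Soule}. If a hermitian bundle of rank $r$ on a regular projective arithmetic surface is semistable on the geometric generic fibre, then $\wh{\deg}\,(2r\,\wh c_2-(r-1)\wh c_1^{\,2})\geq0$.

\begin{proof}[Proof of Theorem \ref{precise}{\rm (b)}]
We may replace $\cX$ by a regular alteration, since this multiplies the pairing by the degree. By de Jong's theorem \cite[Theorem 8.2]{deJong}, we can then assume the following: $z=\ch_2(E)$ with $E$ unitary, $E$ extends to a vector bundle $\cE$ on $\cX$, and the components of all special fibres are smooth. Choose a hermitian metric on $\cE$, and compute degrees with a relatively ample line bundle on $\cX$.

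Let $\wh z$ be the flat lifting of $z$. We can write
$$
\wh z=\wh{\ch}_2(\cE)+\sum_i b_i[V_i]+a(\eta),
$$
where $b_i\in\Q$ and $V_i$ is a prime divisor in a component $F_i$ of a special fibre. Let $Z\subset X$ be an integral curve. We estimate the three terms along $\ov Z$.

The pullback of $\cE\oplus\cE^\vee$ to a desingularization of $\ov Z$ is generically semistable, with $\wh c_1=0$ and $\wh c_2=-2\,\wh{\ch}_2(\cE)$. Hence $(\wh{\ch}_2(\cE)\,|\,\ov Z)\leq0$.

Since $F_i$ is smooth, $V_i$ is a Cartier divisor on it. So $([V_i]\,|\,\ov Z)$ is a fixed multiple of the degree of $\cO_{F_i}(V_i)$ on the cycle $\ov Z\cdot F_i$. This cycle is effective, of degree at most $\deg Z$. The term is therefore $O(\deg Z)$, and the same holds for $(a(\eta)\,|\,\ov Z)$.

Thus $\langle y,z\rangle\leq C\deg y$ for all effective $y\in CH_1(X)$. By Lemma \ref{infinitesimal} we can take $y=\epsilon\Theta\pm w$, which gives
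$$
\epsilon\langle\Theta,z\rangle\pm\langle w,z\rangle\leq C\epsilon\deg\Theta .
$$
Letting $\epsilon\to0$, we get $\langle w,z\rangle=0$.
\end{proof}

\section{Flat bundles which deform to unitary bundles}\label{variants}

Reznikov's theorem has not been used so far. Combined with the following known consequence of N\'eron's theory (compare \cite[\S4]{Beilinson}), it allows us to deform the monodromy. We extend $\langle\,\cdot\,,w\rangle$ to cycles over $\ov K$ by taking the trace and dividing by the degree of a field of definition.

\begin{lemma}\label{algtrivial}
Suppose $z\in CH^p(X_{\ov K})$ is algebraically trivial and has zero Abel--Jacobi image, with rational coefficients. Then $\langle z,w\rangle=0$ for all admissible $w$.
\end{lemma}
\begin{proof}
Up to a multiple, $z=\Gamma_*b_0$. Here $\Gamma$ is a family of cycles over a smooth projective curve $T$ with Jacobian $J$, and $b_0\in J(\ov K)$.

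The function $t\mapsto\langle\Gamma_t,w\rangle$ is a Weil height on $T$ for the class $\Gamma^*w$, which has degree zero. It suffices to check this on the generators \eqref{generators}. The first kind gives a bounded function. For the second, use that the height of a cycle in projective space and the height of its Chow form differ by at most a constant times the degree \cite[\S4.3]{BGS}.

So the homomorphism $b\mapsto\langle\Gamma_*b,w\rangle$ differs from the N\'eron--Tate height of the class $\Gamma^*w\in{\rm Pic}^0(T)_\Q={\rm Pic}^0(J)_\Q$ by a homomorphism which is bounded on the image of $T$. This difference is then bounded on $J(\ov K)$, hence zero.

A multiple of $b_0$ lies in the neutral component $B$ of the kernel of $\Gamma_*:J_\C\to J^p(X_\C)$, and $B$ is defined over $\ov K$. The class $\Gamma^*w$ is in the image of the dual map $\Gamma^*:J^{d+1-p}(X_\C)\to{\rm Pic}^0(J_\C)$, so it restricts to zero on $B$. Its N\'eron--Tate height therefore vanishes at $b_0$.
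\end{proof}

\begin{corollary}\label{deform}
Suppose $(E,\nabla)$ is a flat bundle on $X$ whose monodromy lies in the same connected component of ${\rm Hom}(\pi_1(X(\C)),GL_r(\C))$ as a unitary representation. If $z\in CH^p(X)$ is a polynomial in the Chern classes of $E$ and $p\geq3$, then $\langle z,w\rangle=0$ for all admissible $w$.
\end{corollary}
\begin{proof}
The representation space is analytically isomorphic to the algebraic moduli space of framed flat bundles \cite{Simpson2}. So $E_\C$ lies in a connected algebraic family of flat bundles with a unitary member. Semistability is an open condition. By spreading out and specializing, we get a connected family over $\ov K$ which contains $E$ and a flat bundle $E_0$ that is semistable as a vector bundle. By \cite[Theorem 2]{Simpson1} and the Uhlenbeck--Yau theorem, $E_0$ is unitary in our sense.

Let $z_0$ be the same polynomial in the Chern classes of $E_0$. Then $\langle z_0,w\rangle=0$, by Corollary \ref{kernel} applied over a field of definition of $E_0$. The class $z-z_0$ is algebraically trivial. Both $z$ and $z_0$ vanish in rational Deligne cohomology, by Reznikov's theorem \cite{Reznikov} and because a product of two homologically trivial classes vanishes there. Lemma \ref{algtrivial} now gives $\langle z-z_0,w\rangle=0$.
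\end{proof}

\end{document}
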